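\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{mythe}{Theorem}[section]
\newtheorem{lem}[mythe]{Lemma}
\newtheorem{cor}[mythe]{Corollary}
\newtheorem{pro}[mythe]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
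\newcommand{\ee}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\sgn}{sgn}

\title[Unitary Correlation Norms]{The Optimal Constant Between the Unitary Correlation Norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harris and Paulsen proved that Connes' embedding problem asks precisely whether two cross norms $\|\cdot\|_{qa}$ and $\|\cdot\|_{qc}$ on $M_n\otimes M_n$ agree for every $n$. We determine how far apart these norms can be. We prove that $\|\cdot\|_{qc}\le\|\cdot\|_{qa}\le\frac{\pi}{2}\|\cdot\|_{qc}$, and that no constant smaller than $\frac{\pi}{2}$ works for all $n$. It follows that $\frac{\pi}{2}$ is the supremum of the ratio of commuting bias to entangled bias over all quantum XOR games. It is also the best constant in the decomposition form of the operator space Grothendieck inequality for matrix algebras.
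\end{abstract}

\maketitle

\section*{Introduction}

Connes' embedding problem asks whether every tracial von Neumann algebra with separable predual can be approximated in moments by matrices. Harris and Paulsen \cite{HP} recast it as a question about two norms on $M_n\otimes M_n$. The unit ball $B_{qc}(n,n)$ of the first consists of the correlations of two unitary operator matrices with commuting entries. The unit ball $B_{qa}(n,n)$ of the second is the closure of the set of such correlations arising from finite-dimensional tensor products. Their main theorem says that the embedding problem has a positive answer exactly when the two norms coincide for all $n$.

The answer is now known to be negative, by the work of Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY}. Building on the non-hyperlinear groups of \cite{Thom,ALT}, Gao, Yu and Zhi have since separated the two models by an explicit linear system game \cite{GYZ}, and also by synchronous correlations with eight binary questions \cite{GYZ2}. In the other direction, the operator space Grothendieck inequality of Pisier and Shlyakhtenko \cite{PS}, in the form given by Haagerup and Musat \cite{HM}, implies that $\|\cdot\|_{qa}\le 2\|\cdot\|_{qc}$. Thus the constant
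$$\kappa=\sup\left\{\frac{\|X\|_{qa}}{\|X\|_{qc}}: n,m\ge 2,\ 0\ne X\in M_n\otimes M_m\right\}$$
satisfies $1<\kappa\le 2$. We know of no earlier result that improves the upper bound or moves the lower bound appreciably away from $1$.

The main result of this paper, Theorem \ref{main}, is that $\kappa=\frac{\pi}{2}$. As consequences, we find the largest advantage that commuting strategies can have in the quantum XOR games of \cite{RV}, and we replace the constant $2$ in the decomposition theorem of \cite[\S3]{HM} by the optimal constant $\frac{\pi}{2}$ in the case of matrix algebras. The lower bound on $\kappa$ uses the game of \cite{GYZ}, while the upper bound is independent of that work. We do not determine the least $n$ for which the two norms differ.

Several ideas are borrowed. The use of free Gaussian variables and of QWEP comes from \cite{PS}. Rounding by bounded functions of Gaussian variables is the method of Krivine \cite{Krivine} and Haagerup \cite{Haagerup}. The operator $\Theta$ of Section \S3 is a free version of the one proposed by Haagerup \cite{Haagerup} and K\"onig \cite{Konig} for the classical Grothendieck constants; the real classical analogue of our inequality for $\Theta$ is false \cite{BMMN}. The plan of transporting a Gaussian example through a two-player game follows \cite{RS,BRS}. Our random subgroups and auxiliary variables are modelled on the subspaces and advice of \cite{KMS}, and the linearity test was analyzed for entangled players in \cite{IV}.

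Section \S1 collects the results that we quote. In Section \S2 we prove that $\kappa\le\frac{\pi}{2}$. Section \S3 contains an inequality, with constant $\frac{2}{\pi}$, for elements of a graded tracial algebra that satisfy a certain quartic identity. In Section \S4 we build such an algebra from a linear system game. Lastly, in Section \S5 we combine these results to show that $\kappa\ge\frac{\pi}{2}$.

\section{Preliminaries}

Inner products are linear in the first variable. Every tracial state is denoted by $\tau$, with $\|y\|_2=\tau(y^*y)^{1/2}$, and $\Tr$ is the unnormalized matrix trace. A \textbf{symmetry} is a self-adjoint unitary. Unless stated otherwise, $\bE$ denotes a uniform average over a finite set.

The \textbf{correlation} of operator matrices $U=(U_{ij})_{i,j=1}^n$ and $V=(V_{k\ell})_{k,\ell=1}^m$ in a unit vector $\psi$ is
$$X=\sum_{i,j,k,\ell}\la U_{ij}V_{k\ell}\psi,\psi\ra\,E_{ij}\otimes E_{k\ell}\in M_n\otimes M_m.$$
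The set $B_{qc}(n,m)$ consists of the correlations of unitaries $U,V$ whose entries generate commuting $C^*$-algebras. We obtain $B_q(n,m)$ by requiring the entries of $U$ and of $V$ to act on the two factors of a finite-dimensional tensor product, and $B_{qa}(n,m)$ is the closure of $B_q(n,m)$.

\begin{mythe}
\emph{(Harris-Paulsen, \cite[\S3]{HP})}
\label{HPfacts}
The sets $B_{qa}(n,m)\subseteq B_{qc}(n,m)$ are the closed unit balls of norms $\|\cdot\|_{qa}$ and $\|\cdot\|_{qc}$. If $U\in M_n(\cC_1)$ and $V\in M_m(\cC_2)$ are contractions over unital $C^*$-algebras and $\varphi$ is a state on $\cC_1\otimes_{\min}\cC_2$, then $(\varphi(U_{ij}\otimes V_{k\ell}))\in B_{qa}(n,m)$.
\end{mythe}

In particular, replacing $U$ and $V$ by square submatrices shows that the sets $B_{qa}$ are stable under passing to corners. Replacing $U,V$ by $U^*,V^*$ shows that $B_{qa}$ and $B_{qc}$ are stable under $X\mapsto X^*$. We will also use the \textbf{Haagerup norm}
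$$\|X\|_h=\inf\left\{\Big\|\sum_r A_rA_r^*\Big\|^{1/2}\Big\|\sum_r B_r^*B_r\Big\|^{1/2}: X=\sum_r A_r\otimes B_r\right\}.$$

A $C^*$-algebra is \textbf{QWEP} if it is a quotient of a $C^*$-algebra $\mathcal W$ with the weak expectation property. For such $\mathcal W$, Kirchberg \cite{Kirchberg} proved that $\mathcal W\otimes_{\min}C^*(F_\infty)=\mathcal W\otimes_{\max}C^*(F_\infty)$. The following consequence is standard.

\begin{lem}
\label{qwep}
Let $\cR$ be a QWEP von Neumann algebra on $\cH$, and let $U\in M_n(\cR)$ and $V\in M_m(\cR')$ be contractions. The correlation of $U$ and $V$ in any unit vector belongs to $B_{qa}(n,m)$.
\end{lem}

\begin{proof}
Write $\cR$ as a quotient of a unital $\mathcal W$ as above, and write the unital $C^*$-algebra generated by the entries of $V$ as a quotient of $C^*(F_\infty)$. Lift $U$ and $V$ to contractions. The vector defines a state on $\mathcal W\otimes_{\max}C^*(F_\infty)=\mathcal W\otimes_{\min}C^*(F_\infty)$, so Theorem \ref{HPfacts} applies.
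\end{proof}

Let $\cF(\cH)$ be the full Fock space over $\cH$, with vacuum $\Omega$ and left creation operators $\ell(\xi)$. The algebra in the next theorem is a free Araki-Woods algebra.

\begin{mythe}
\emph{(Pisier-Shlyakhtenko, \cite{PS}; Nou, \cite{Nou})}
\label{araki}
Let $\xi_1,\dots,\xi_p$ be a linear basis, not necessarily orthogonal, of a Hilbert space $\cH_0$. The von Neumann algebra generated on $\cF(\cH_0)$ by the operators $\ell(\xi_i)+\ell(\xi_i)^*$ is QWEP.
\end{mythe}

Consider a finite system of linear equations over $\bZ_2$, with three variables in each equation. In the associated game $\fG$, the referee chooses an equation $e$ and a variable $v\in e$ uniformly. Alice receives $e$ and returns an assignment satisfying it. Bob receives $v$ and returns a bit. They win if their answers agree on $v$. We write $\omega^*$ for the supremum of the winning probabilities of finite-dimensional entangled strategies.

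\begin{mythe}
\emph{(Gao-Yu-Zhi, \cite{GYZ})}
\label{system}
There is such a system with $\omega^*(\fG)<1$ for which the distinguished central involution $J$ of the solution group is not the identity.
\end{mythe}

We fix this system for the rest of the paper. Cutting the von Neumann algebra of the solution group by $(1-J)/2$ gives a tracial von Neumann algebra $\cL$ containing a symmetry $\sigma_v$ for each variable $v$. The three symmetries of an equation $e$ commute, and their product is $(-1)^{b_e}$, where $b_e$ is the right-hand side of $e$.

Alice's answer in $\fG$ determines Bob's only winning answer, so $\fG$ is a projection game. We write $\fG^{\otimes p}$ for its $p$-fold parallel repetition.

\begin{mythe}
\emph{(Dinur-Steurer-Vidick, \cite{DSV})}
\label{repetition}
If $\fG$ is a projection game and $\omega^*(\fG)<1$, then $\omega^*(\fG^{\otimes p})\to0$ as $p\to\infty$.
\end{mythe}

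\section{Rounding Commuting Correlations}

The upper bound comes from a pair of functions of a semicircular variable, chosen so that all non-linear terms in their correlation disappear.

\begin{pro}
\label{rounding}
If $Z=Z^*\in M_n\otimes M_m$ and $\|Z\|_h<1$, then $\frac{2}{\pi}Z\in B_{qa}(n,m)$.
\end{pro}

\begin{proof}
Write $Z=\sum_{r=1}^p A_r\otimes B_r$ with $\|\sum A_rA_r^*\|<1$ and $\|\sum B_r^*B_r\|<1$. After appending terms of the forms $A\otimes0$ and $0\otimes B$, we may assume that both sums equal the identity and that the $A_r$ span $M_n$. Let $\ell_r$ and $\ell_r'$ be the left and right creation operators on $\cF(\bC^p)$ associated with the standard basis $(e_r)$. Define isometries on $\bC^n\otimes\bC^m\otimes\cF(\bC^p)$ by
$$L=\sum_r A_r^*\otimes1\otimes\ell_r,\qquad L'=\sum_r1\otimes B_r\otimes\ell_r'.$$
We have $[\ell_r,\ell'_{r'}]=0$ and $[\ell_r^*,\ell'_{r'}]=\delta_{rr'}P_\Omega$, where $P_\Omega$ is the projection onto the vacuum. Hence $s=L+L^*$ and $s'=L'+L'^*$ satisfy
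$$[s,s']=(Z-Z^*)\otimes P_\Omega=0.$$
Regarding $s$ as an $n\times n$ matrix and $s'$ as an $m\times m$ matrix of operators on $\cF(\bC^p)$, we conclude that their entries generate commuting von Neumann algebras.

Let $\iota\xi=\xi\otimes\Omega$ for $\xi\in\bC^n\otimes\bC^m$. For a unit vector $\xi$, the vectors $L^j\iota\xi$ are orthonormal and span a reducing subspace on which $L$ is the unilateral shift. Thus, for a bounded real Borel function $\varphi$ on $[-2,2]$,
$$\varphi(s)\iota\xi=\sum_{j\ge0}\varphi_j\,L^j\iota\xi,$$
where $\varphi_j$ are the coefficients of $\varphi$ in the orthonormal polynomials $1,x,x^2-1,\dots$ of the measure $\frac{1}{2\pi}\sqrt{4-x^2}\,dx$. The same formula holds for $s'$ and $L'$. Take
$$\alpha(x)=\frac{x}{2},\qquad \beta(x)=\sgn(x)\sqrt{1-\frac{x^2}{4}},$$
with $\sgn(0)=1$. The only non-zero coefficient of $\alpha$ is $\alpha_1=\frac12$, while
$$\beta_1=\frac{1}{2\pi}\int_0^2x(4-x^2)\,dx=\frac{2}{\pi}.$$
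Both $L^j\iota$ and $L'^j\iota$ take values in the $j$-particle space, and $\iota^*L^*L'\iota=Z$. Therefore
$$\iota^*\alpha(s)\beta(s')\iota=\iota^*\beta(s)\alpha(s')\iota=\frac1\pi Z.$$
Since $\alpha^2+\beta^2=1$, the operators $U_\pm=(\alpha\pm i\beta)(s)$ and $V_\pm=(\beta\mp i\alpha)(s')$ are unitary. Their correlations $X_\pm=\iota^*U_\pm V_\pm\iota$ in the vector $\Omega$ satisfy
$$\tfrac12(X_++X_-)=\iota^*\big(\alpha(s)\beta(s')+\beta(s)\alpha(s')\big)\iota=\tfrac{2}{\pi}Z.$$

It remains to see that $X_\pm\in B_{qa}(n,m)$. The entries of $s$ are $\ell(\xi_{ij})+\ell(\xi_{ji})^*$, where $\xi_{ij}=\sum_r(A_r^*)_{ij}e_r$. These $n^2$ vectors are linearly independent, because the $A_r$ span $M_n$. Let $\cH_0$ be their span. Then $\cF(\cH_0)$ reduces the entries of $s$. Taking linear combinations along a basis of $M_n$ made of self-adjoint matrices, we see that the restricted entries generate an algebra $\cR$ as in Theorem \ref{araki}. Compressing the entries of $V_\pm$ to $\cF(\cH_0)$ gives contractions in $M_m(\cR')$ and does not change $X_\pm$. Now apply Lemma \ref{qwep}.
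\end{proof}

\begin{mythe}
\label{upper}
For every $X\in M_n\otimes M_m$,
$$\|X\|_{qa}\le\frac{\pi}{2}\max\{\|X\|_h,\|X^*\|_h\}\le\frac{\pi}{2}\|X\|_{qc}.$$
\end{mythe}

\begin{proof}
Suppose that $\|X\|_h<1$ and $\|X^*\|_h<1$. Choose representations $X=\sum A_r\otimes B_r$ and $X^*=\sum A_r'\otimes B_r'$ in which all four sums occurring in the Haagerup norm have norm less than $1$. Then
$$Z=\sum_r(E_{12}\otimes A_r)\otimes(E_{12}\otimes B_r)+\sum_r(E_{21}\otimes A_r')\otimes(E_{21}\otimes B_r')$$
is a self-adjoint element of $M_{2n}\otimes M_{2m}$ with $\|Z\|_h<1$, and $X$ is a corner of $Z$. Proposition \ref{rounding} gives the first inequality.

Next, let $X\in B_{qc}(n,m)$ be the correlation of $U$ and $V$ in $\psi$. Choose an orthonormal basis $(e_r)$ for the span of the vectors $V_{k\ell}\psi$, and set $A_r=(\la U_{ij}e_r,\psi\ra)$ and $B_r=(\la V_{k\ell}\psi,e_r\ra)$. Then $X=\sum A_r\otimes B_r$. The row $(A_r)$ is a compression of $U$ and the column $(B_r)$ is a compression of $V$, so $\|X\|_h\le1$. The same applies to $X^*\in B_{qc}(n,m)$.
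\end{proof}

\section{An Inequality in Graded Algebras}

Let $\cM$ be a von Neumann algebra with a faithful normal tracial state. By a \textbf{grading} of $\cM$ we mean a weak$^*$ dense $*$-subalgebra $\cT=\bigoplus_{j\ge0}\cT_j$ with the following properties:
\begin{itemize}
\item the subspaces $\cT_j$ are self-adjoint and mutually orthogonal in $L^2(\cM)$;
\item $\cT_0$ is a unital $C^*$-subalgebra of $\cM$, and each $\cT_j$ is a $\cT_0$-bimodule;
\item multiplication by $(-1)^j$ on $\cT_j$ defines an automorphism of $\cT$.
\end{itemize}
This automorphism preserves $\tau$, so it extends to $\cM$ and to $L^2(\cM)$. An element is \textbf{odd} if the automorphism changes its sign. The odd part of a contraction is a contraction.

Let $P_j$ be the orthogonal projection onto the closure of $\cT_j$ in $L^2(\cM)$, and define
$$\Theta=\sum_{j\ge0}(-1)^{\lfloor j/2\rfloor}P_j.$$
This is a symmetry of $L^2(\cM)$ that fixes $\cT_0$ and commutes with the adjoint and with both actions of $\cT_0$. For odd $y_1,\dots,y_4\in\cT$, put
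$$\Delta(y_1,y_2,y_3,y_4)=\sum_{i\in\bZ_4}\tau\big(\Theta(\Theta y_i\cdot\Theta y_{i+1})\,y_{i+2}\,y_{i+3}\big).$$
An odd element $y\in\cT$ is \textbf{planar} if $\Delta(y,y_2,y_3,y_4)=0$ for all odd $y_2,y_3,y_4\in\cT$. The planar elements form a $\cT_0$-bimodule, since $\Delta(ayb,y_2,y_3,y_4)=\Delta(y,by_2,y_3,y_4a)$ for $a,b\in\cT_0$.

\begin{mythe}
\label{konig}
Let $F,F'\in\cM$ be self-adjoint contractions, and suppose that $F$ lies in the $L^2$-closure of the planar elements. For every positive invertible $\rho\in\cT_0$,
$$\tau\big(\rho\,(\Theta F)\,\rho\,F'\big)\le\frac{2}{\pi}\,\tau(\rho^2).$$
\end{mythe}

\begin{proof}
Put $d=\rho^{1/2}$, $\widetilde F=dFd$ and $h=\Theta\widetilde F$. Then $h$ is an odd self-adjoint element of $L^2(\cM)$. Fix $\lambda>0$ and define self-adjoint elements
$$r=\frac{h}{\lambda^2+h^2},\qquad y=\frac{h^2}{\lambda^2+h^2},\qquad z=\Theta r,\qquad u=\Theta y.$$
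Here $r,y\in\cM$, the element $r$ is odd, and $hr=rh=y$.

We first claim that
\begin{equation}
\label{orth}
\operatorname{Re}\tau(u\widetilde Fz)=0.
\end{equation}
By Kaplansky's density theorem, there is a bounded sequence of odd elements $r_p\in\cT$ converging to $r$ in $L^2$. Let $z_p=\Theta r_p\in\cT$. For planar $w$ we have $\Delta(w,z_p,w,z_p)=0$, which says that
$$\tau\big(\Theta((\Theta w)\,r_p)\,wz_p\big)+\tau\big(\Theta(r_p\,\Theta w)\,z_pw\big)=0.$$
For fixed $p$, both terms are $L^2$-continuous in $w$. We may therefore take $w=\widetilde F$. As $p\to\infty$, the elements $hr_p$ and $r_ph$ tend to $y$ in $L^2$, because $(r_p)$ is bounded. Also $\widetilde Fz_p\to\widetilde Fz$ and $z_p\widetilde F\to z\widetilde F$ in $L^2$, because $\widetilde F$ is bounded. Hence $\tau(u\widetilde Fz)+\tau(uz\widetilde F)=0$. These two terms are complex conjugates, which proves (\ref{orth}).

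Now set $\xi=du+\lambda Fdz$. Using (\ref{orth}), the bound $\|F\|\le1$, and the identity $y^2+\lambda^2r^2=y$, we obtain
$$\|\xi\|_2^2\le\|du\|_2^2+\lambda^2\|dz\|_2^2=\|dy\|_2^2+\lambda^2\|dr\|_2^2=\tau(\rho y).$$
For $a\in\cT_0$ we have $\tau(au)=\tau(ay)$ and $\tau(a\widetilde Fz)=\tau(ahr)=\tau(ay)$. Since $Fdz=d^{-1}\widetilde Fz$, the element $b=d^3(\rho+\lambda)^{-1}$ satisfies
$$\tau(b\xi)=\tau\big(b(d+\lambda d^{-1})y\big)=\tau(\rho y).$$
The Cauchy-Schwarz inequality now gives $\tau(\rho y)\le\|b\|_2^2$; that is,
$$\tau\left(\rho\,\frac{h^2}{\lambda^2+h^2}\right)\le\tau\left(\frac{\rho^3}{(\rho+\lambda)^2}\right).$$
Integrating over $0<\lambda<\infty$ yields $\frac{\pi}{2}\tau(\rho|h|)\le\tau(\rho^2)$. Finally, $-\rho\le dF'd\le\rho$, so
$$\tau\big(\rho\,(\Theta F)\,\rho\,F'\big)=\tau(h\,dF'd)\le\tau(\rho|h|)\le\frac2\pi\tau(\rho^2).\qedhere$$
\end{proof}

\section{Graded Algebras from a Linear System Game}

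For an equation $e$, let $H_e\subseteq\cL$ be the group generated by $-1$ and the $\sigma_v$ with $v\in e$. It has at most $16$ elements. For a variable $v$, let $H_v$ be the group generated by $-1$ and $\sigma_v$. Given a $k$-tuple of equations $x=(e_1,\dots,e_k)$, define
$$H_x=\{S^1\otimes\cdots\otimes S^k:S^i\in H_{e_i}\}\subseteq\cL^{\otimes k}.$$
This is a finite group of commuting symmetries, and hence a vector space over $\bF_2$. Let $\cA_x$ be the set of characters $a$ of $H_x$ with $a(-1)=-1$. Evaluating $a\in\cA_x$ on the $\sigma_v$ in the $i$-th tensor factor gives an assignment satisfying $e_i$. A function on $H_x$ is \textbf{folded} if $\varphi(-S)=-\varphi(S)$; equivalently, its Fourier coefficients $\widehat\varphi(a)=\bE_S\,a(S)\varphi(S)$ vanish outside $\cA_x$.

The next lemma is the only place where we use $\omega^*(\fG)<1$.

\begin{lem}
\label{test}
For each $r\ge0$ there is a sequence $\ee_k\to0$ with the following property. Let $N$ be a finite-dimensional $C^*$-algebra with a tracial state. Choose a $k$-tuple $x$ uniformly, choose $S_1,S_2,S_3\in H_x$ and $T\in H_x^r$ independently and uniformly, and put $S_4=S_1S_2S_3$. Let $\varphi_1(S,T)$ and $\varphi^x_i(S,T)$, $i=2,3,4$, be functions into the unit ball of $N$, where $\varphi_1$ does not depend on $x$ and each $\varphi_i^x$ is folded in $S$. Then
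$$\big|\bE\,\tau\big(\varphi_1(S_1,T)\varphi_2^x(S_2,T)\varphi_3^x(S_3,T)\varphi_4^x(S_4,T)\big)\big|\le\ee_k.$$
\end{lem}

\begin{proof}
For fixed $x$ and $T$, let $\alpha_a,\mu_a,\beta_a$ be the Fourier coefficients of $\varphi_2^x,\varphi_3^x,\varphi_4^x$. By Parseval's identity,
\begin{equation}
\label{povm}
\sum_a\alpha_a\alpha_a^*\le1,\qquad \sum_a\beta_a^*\beta_a\le1,\qquad\|\mu_a\|\le1.
\end{equation}
Put $w_a=\alpha_a\mu_a\beta_a$ and $W=\sum_{a\in\cA_x}a(S)w_a$, where $S=S_1$. The quantity to be bounded is $|\bE\,\tau(\varphi_1(S,T)W)|$.

We may sample $(x,S,T)$ one tensor factor at a time, as independent triples $(e_i,S^i,T^i)$. Given $e_i$, each value of $(S^i,T^i)$ has probability at least $\gamma=16^{-r-1}$. We can therefore generate each triple as follows. With probability $\gamma$, we \emph{mark} the index $i$, draw $(e_i,v_i)$ as in $\fG$, take $S^i$ uniformly in $H_{v_i}$, and set $T^i=(1,\dots,1)$. Otherwise, we draw the triple from the complementary distribution. Let $I$ be the set of marked indices. Let $\cE$ be the $\sigma$-algebra generated by $I$, the unmarked triples, and the pairs $(v_i,S^i)$ for $i\in I$.

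Since $\varphi_1(S,T)$ is $\cE$-measurable, the square of our quantity is at most $\bE\|\bE[W\mid\cE]\|_2^2$. Let $x'$ be a copy of $x$ that is conditionally independent of $x$ given $\cE$, and use primes for the coefficients associated with $(x',T)$. Then
$$\bE\|\bE[W\mid\cE]\|_2^2=\bE\sum_{a\in\cA_x,\,a'\in\cA_{x'}}a(S)a'(S)\,\tau(w_{a'}'^*w_a).$$
Write $a\sim a'$ if $a$ and $a'$ assign the same value to $v_i$ for every $i\in I$. Averaging over the $S^i$ with $i\in I$ removes all other pairs. Moreover,
$$|\tau(w_{a'}'^*w_a)|\le\|\alpha_{a'}'^*\alpha_a\|_2\,\|\beta_a\beta_{a'}'^*\|_2.$$
By the Cauchy-Schwarz inequality, the expectation above is at most
$$\Big(\bE\sum_{a\sim a'}\tau(\alpha_a\alpha_a^*\,\alpha'_{a'}\alpha_{a'}'^*)\Big)^{1/2}\Big(\bE\sum_{a\sim a'}\tau(\beta_a^*\beta_a\,\beta_{a'}'^*\beta'_{a'})\Big)^{1/2}.$$

Condition on $I$ and the unmarked triples, which also determine $T$. By (\ref{povm}), the operators $\alpha_a\alpha_a^*$ can be completed to a measurement that depends only on $(e_i)_{i\in I}$. In the game $\fG^{\otimes|I|}$, let Alice use this measurement. Let Bob sample $x'$ from his questions $(v_i)_{i\in I}$ and use the transpose of the measurement for $x'$. With the mixture of maximally entangled states determined by $\tau$, they win with probability at least the conditional value of the first expectation. The second expectation is treated in the same way. Thus we may take $\ee_k^2=\bE\,\omega^*(\fG^{\otimes|I|})$. Since $|I|$ is binomial with parameters $k$ and $\gamma$, Theorem \ref{repetition} shows that $\ee_k\to0$.
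\end{proof}

For a finite set $\cA$, let $\Gamma(\cA)$ be the free product of copies of $\bZ_2$ with generators $g_a$, $a\in\cA$. For $\ba\in\cA^j$, write $g_\ba=g_{a_1}\cdots g_{a_j}$, and call $\ba$ \textbf{reduced} if $a_i\ne a_{i+1}$ for all $i$. A \textbf{tensor} of order $j$ is a map $t$ from $\cA^j$ to a $C^*$-algebra. It is reduced if it vanishes on all tuples that are not reduced. We put
$$g(t)=\sum_\ba g_\ba\otimes t(\ba),\qquad (t\otimes t')(\ba,\ba')=t(\ba)t'(\ba'),$$
so that $g(t\otimes t')=g(t)g(t')$. When $\cA=\cA_x$, the \textbf{kernel} of $t$ is the function
$$K_t(\bS)=\sum_\ba a_1(S_1)\cdots a_j(S_j)\,t(\ba),\qquad \bS\in H_x^j.$$
It is folded in each variable.

Two formulas follow from the orthogonality of characters. First, let $D_it$ be the product of $t$ with the indicator of $a_i=a_{i+1}$. Then
\begin{equation}
\label{diag}
K_{D_it}(\bS)=\bE_{S\in H_x}K_t(\dots,S_iS,S_{i+1}S,\dots).
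\end{equation}
Second, for a partition $\cP$ of $\{1,\dots,j\}$, let $\Sigma_\cP(t)$ be the sum of $t(\ba)$ over the tuples that are constant on each block. Then
\begin{equation}
\label{partition}
\Sigma_\cP(t)=\bE\Big[K_t(\bS)\ \Big|\ \prod_{i\in B}S_i=1\text{ for every block }B\in\cP\Big].
\end{equation}

Let $(N_k)$ be a sequence of finite-dimensional $C^*$-algebras with faithful tracial states, and fix a free ultrafilter $\cU$ on $\mathbb N$. A \textbf{tame tensor} is a family $t=(t_k^x)$ of tensors $t_k^x:\cA_x^j\to N_k$ of a fixed order, indexed by $k$ and by the $k$-tuples $x$, whose kernels are uniformly bounded. We call it \textbf{blind} if
$$K_{t_k^x}(\bS)=\bE_{T\in H_x^r}\,\varphi_k(\bS,T)$$
for some fixed $r$ and some uniformly bounded functions $\varphi_k$ that do not depend on $x$.

Give $\bigoplus_xL(\Gamma(\cA_x))\otimes N_k$ the trace that averages over $x$, and form the tracial ultraproduct of these algebras along $\cU$.

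\begin{lem}
\label{algebra}
Every tame tensor $t$ defines an element $g(t)$ of the ultraproduct. Let $\cT$ be the span of these elements, and let $\cT_j$ consist of those for which $t$ is reduced of order $j$. Then $\cT=\bigoplus_j\cT_j$ is a grading of the von Neumann algebra $\cM$ that it generates.
\end{lem}

\begin{proof}
For reduced $t$ of order $j$, we have $\|g(t)\|\le(j+1)\|K_t\|_\infty$. This is a form of Haagerup's inequality with operator coefficients \cite{Buchholz}, and we recall the argument. On $\ell^2(\Gamma(\cA_x))$, write $g_a=c_a+c_a^*$, where $c_a$ is the part of $g_a$ that increases word length. The $c_a$ are partial isometries with orthogonal ranges. Hence, for reduced $\ba$,
$$g_\ba=\sum_{i=0}^jc_{a_1}\cdots c_{a_i}c_{a_{i+1}}^*\cdots c_{a_j}^*.$$
The $i$-th part of $g(t)$ is the product of a contractive row, the matrix $(t(\ba',\ba''))$ indexed by $\cA_x^i\times\cA_x^{j-i}$, and a contractive column. In the bases of characters, this matrix represents the integral operator with kernel $K_t$ between two probability spaces. Its norm is therefore at most $\|K_t\|_\infty$.

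Now let $t$ be any tame tensor of order $j$. By (\ref{diag}), each $D_it$ is tame. The tensor $\prod_i(1-D_i)t$ is reduced, and it differs from $t$ by a sum of tensors $D_it'$ with $t'$ tame. Since $g_a^2=1$, we have $g(D_it')=g(t'')$ for a tensor $t''$ of order $j-2$ with kernel $\bE_SK_{t'}(\dots,S,S,\dots)$. By induction, $g(t)$ is a finite sum of elements given by reduced tame tensors.

Tame tensors are closed under $\otimes$, and under reversing the tuple and taking adjoints. Thus $\cT$ is a $*$-algebra. The spaces $\cT_j$ are orthogonal because they involve words of different lengths, and the required automorphism is induced by $g_a\mapsto-g_a$. Lastly, $\cT_0$ is the image of the $C^*$-algebra of bounded families in the $N_k$, and each $\cT_j$ is a bimodule over it.
\end{proof}

\begin{pro}
\label{planar}
If $t$ is a blind reduced tame tensor of odd order, then $g(t)$ is planar.
\end{pro}

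\begin{proof}
Let $t_1=t$, and let $t_2,t_3,t_4$ be reduced tame tensors of odd orders. If $w,w'$ are reduced words of odd length and $\nu$ pairs of letters cancel in $ww'$, then $\Theta(\Theta w\cdot\Theta w')=-(-1)^\nu ww'$. Hence $-\Delta(g(t_1),\dots,g(t_4))$ is the limit along $\cU$ of
\begin{equation}
\label{quartic}
\bE_x\sum_{w_1w_2w_3w_4=1}\Big(\sum_{i\in\bZ_4}(-1)^{\nu_i}\Big)\,\tau\big(t_1(w_1)t_2(w_2)t_3(w_3)t_4(w_4)\big),
\end{equation}
where $\nu_i$ is the number of cancellations in $w_iw_{i+1}$. Consider the vertices $p_i=w_1\cdots w_i$, $i\in\bZ_4$, of the Cayley tree. Then $\nu_i$ is the distance from $p_i$ to the geodesic $[p_{i-1},p_{i+1}]$.

Suppose first that $[p_0,p_2]$ and $[p_1,p_3]$ meet. Their intersection is a segment, possibly a single vertex, and $\nu_i$ is the distance from $p_i$ to this segment. Each geodesic has one endpoint attached at each end of the segment. The four vertices thus split into two pairs $\{p_i,p_{i+1}\}$, each satisfying $\nu_i+\nu_{i+1}=|w_{i+1}|$. These lengths are odd, so the sum of the four signs in (\ref{quartic}) is zero.

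In the remaining case, the two geodesics are joined by a bridge labelled by a non-empty word $u$. Let $v_i$ label the path from the nearer end of the bridge to $p_i$. Then
$$w_1=v_0^{-1}uv_1,\quad w_2=v_1^{-1}u^{-1}v_2,\quad w_3=v_2^{-1}uv_3,\quad w_4=v_3^{-1}u^{-1}v_0,$$
and $\nu_i=|u|+|v_i|$. Conversely, five words $u,v_0,\dots,v_3$ with $u$ non-empty arise in this way, exactly once, provided that these four concatenations are reduced, $v_0$ and $v_2$ have no common first letter, and $v_1$ and $v_3$ have no common first letter.

Fix the five lengths. There are finitely many choices, and they determine the signs. The first condition can be ignored, because the $t_i$ are reduced. Inclusion-exclusion on the other two writes this part of (\ref{quartic}) as a linear combination of at most four terms
$$\bE_x\,\tau\big(\Sigma_\cP(t_1\otimes t_2\otimes t_3\otimes t_4)\big).$$
In each $\cP$, the occurrences of the first letter of $u$ form a block with exactly one position in each of the four tensors. Apply (\ref{partition}), and call the variables of this block $S_1,\dots,S_4$. All other variables are products of a bounded number of independent uniform elements of $H_x$. Collect these elements, together with the auxiliary variables from the blindness of $t_1$, into a tuple $T$. Up to a constant factor, the term now has the form considered in Lemma \ref{test}, and so it tends to $0$.
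\end{proof}

We will compare $\cM$ with algebras whose generating sets do not grow with $k$. For $q=(q_1,\dots,q_R)\in H_x^R$, define $\pi_q:\cA_x\to\{\pm1\}^R$ by $\pi_q(a)=(a(q_1),\dots,a(q_R))$. We also write $\pi_q$ for the induced $*$-homomorphism of group algebras. Thus $\pi_qg(t)=g(t^q)$, where $t^q(\bb)$ is the sum of the $t(\ba)$ with $\pi_q(a_i)=b_i$ for all $i$.

For $z\in\bF_2^R$, put $q^z=\prod_iq_i^{z(i)}$, and define $b^z$ for $b\in\{\pm1\}^R$ in the same way. The kernel of a tensor $t'$ on $\{\pm1\}^R$ is $K_{t'}(\bz)=\sum_\bb b_1^{z_1}\cdots b_j^{z_j}t'(\bb)$, where $\bz\in(\bF_2^R)^j$. With this notation,
\begin{equation}
\label{push}
K_{t^q}(\bz)=K_t(q^{z_1},\dots,q^{z_j}).
\end{equation}
A uniform $\bz$ is linearly dependent with probability at most $2^{j-R}$. If $\bz$ is linearly independent and $q$ is uniform, then $(q^{z_1},\dots,q^{z_j})$ is uniform in $H_x^j$. We abbreviate
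$$\Lim=\lim_{R\to\cU}\ \lim_{k\to\cU}\ \bE_x\ \bE_{q\in H_x^R}.$$

\begin{lem}
\label{sampling}
Let $t$ be a tame tensor of order $j$. Then $\Lim\tau(g(t^q))=\tau(g(t))$. If $t$ is reduced, then $\Lim\|g(t^q)-P_jg(t^q)\|_2^2=0$, where $P_j$ retains the words of length $j$.
\end{lem}

\begin{proof}
Formula (\ref{partition}) also holds on $\{\pm1\}^R$, with the condition that the $z_i$ sum to zero on each block. Omit one position from each block. The remaining $z_i$ are independent and uniform, so (\ref{push}) gives
$$\|\bE_q\Sigma_\cP(t^q)-\Sigma_\cP(t)\|\le2^{j+1-R}\|K_t\|_\infty.$$
Consider any function of a tuple that depends only on which of its coordinates are equal. By M\"obius inversion, it is a linear combination of the indicators of being constant on the blocks of a partition, with coefficients independent of the alphabet. Applying this to the function $\tau(g_\ba)$ proves the first assertion.

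Now apply it to the tensor $t(\ba)^*t(\ba')$ and the indicator of ``$\ba=\ba'$ and $\ba$ is reduced''. For reduced $t$, this gives $\Lim\|P_jg(t^q)\|_2^2=\|g(t)\|_2^2$. The first assertion, applied to $g(t)^*g(t)$, gives the same limit for $\|g(t^q)\|_2^2$. The second assertion follows by orthogonality.
\end{proof}

\section{Separating the Unitary Correlation Norms}

We begin by defining the correlations that witness the lower bound. Fix $k$. For each $R\le k$, the group $\Gamma(\{\pm1\}^R)$ is residually finite. It therefore has a finite-dimensional unitary representation $\lambda_R$ whose normalized trace vanishes on every non-trivial word of length at most $2k$. For $q\in\bigcup_xH_x^R$, set
$$U^q=\sum_{b\in\{\pm1\}^R}\lambda_R(g_b)\otimes\prod_{i=1}^R\frac{1+b(i)q_i}{2}.$$
The products are projections summing to $1$, so $U^q$ is a symmetry. Let $U\in M_n(\cL^{\otimes k})$, where $n=n_k$, be the direct sum of the $U^q$ over all $R\le k$ and all $q$. A tuple $q$ is listed only once, even if it belongs to $H_x^R$ for several $x$. Left multiplication by the entries of $U$ and right multiplication by their adjoints, on $L^2(\cL^{\otimes k})$, show that
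$$Y_k=\big(\tau(U_{ij}U_{i'j'}^*)\big)\in B_{qc}(n,n).$$
Since $U=U^*$, we also have $Y_k=Y_k^*$.

For a unital $C^*$-algebra $\cC$ and $f\in M_n(\cC)$, let $f^q$ be the diagonal block of $f$ indexed by $q$. For $1\le j\le k$, define a reduced tensor of order $j$ by
$$f_j^q(\bb)=(\tau\otimes\id)\big((\lambda_R(g_\bb)^*\otimes1)f^q\big)\qquad(\bb\text{ reduced}).$$
If $f$ is a contraction, then Bessel's inequality gives
\begin{equation}
\label{bessel}
\sum_{j,\bb}f_j^q(\bb)^*f_j^q(\bb)\le1,\qquad\sum_{j,\bb}f_j^q(\bb)f_j^q(\bb)^*\le1.
\end{equation}
Let $\chi(\bz)$ be the indicator that $\bz$ is linearly independent. Define a reduced tensor on $\cA_x$ by
$$\Phi^x_{R,j}f(\ba)=\bE_{q\in H_x^R}\,\bE_\bz\ \chi(\bz)\,a_1(q^{z_1})\cdots a_j(q^{z_j})\,K_{f_j^q}(\bz)\qquad(\ba\text{ reduced}).$$
Each value of this tensor is a linear combination of the entries of $f$, with scalar coefficients that do not depend on $f$ or $\cC$. We take the tensor to be zero if $k<\max\{R,j\}$.

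\begin{lem}
\label{phi}
The maps $\Phi^x_{R,j}$ have the following properties.
\begin{enumerate}
\item For every Hilbertian seminorm on $\cC$,
$$\sum_\ba\|\Phi^x_{R,j}f(\ba)\|^2\le\bE_q\sum_\bb\|f_j^q(\bb)\|^2.$$
\item If $f_k\in M_{n_k}(N_k)$ are contractions and $R,j$ are fixed, then the tensors $\Phi^x_{R,j}f_k$ form a blind tame tensor.
\item For $1\le R,R',j\le k$,
$$\sum_\ba\tau\big(\Phi^x_{R,j}U(\ba)\,\Phi^x_{R',j}U(\ba)^*\big)=\delta_{j1}(1-2^{-R})(1-2^{-R'}).$$
\end{enumerate}
\end{lem}

\begin{proof}
The values of $\Phi^x_{R,j}f$ on reduced tuples are Fourier coefficients of the function
$$\varphi^x(\bS)=\bE_\bz\,\chi(\bz)\,\bE_q\big[K_{f_j^q}(\bz)\mid q^{z_1}=S_1,\dots,q^{z_j}=S_j\big].$$
Thus (1) follows from Parseval's identity and Jensen's inequality.

For (2), extend each linearly independent $\bz$ to a basis of $\bF_2^R$. Under the conditioning above, the entries of $q$ are fixed products of $S_1,\dots,S_j$ and of $R-j$ further independent uniform elements of $H_x$. The block $f^q$ depends on $q$ but not on $x$, and $\|K_{f_j^q}\|_\infty\le2^{Rj}$. Hence $\varphi^x$ has the form required in the definition of blindness. The kernel of $\Phi^x_{R,j}f$ is obtained from $\varphi^x$ by taking the folded part in each variable and then applying $\prod_i(1-D_i)$. By (\ref{diag}), both operations preserve this form.

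For (3), note that $U_j^q=0$ for $j\ge2$ and $K_{U_1^q}(z)=q^z$. Therefore $\Phi^x_{R,1}U(a)=(1-2^{-R})\,\bE_{S\in H_x}a(S)S$. The operators $\bE_S\,a(S)S$, for $a\in\cA_x$, are projections summing to $1$.
\end{proof}

A tensor product strategy need not use a maximally entangled state. The next lemma lets us pass to a state with bounded density with respect to a trace.

\begin{lem}
\label{bands}
Let $\eta>0$, and let $\rho\in M_d$ be positive and invertible with $\Tr(\rho^2)=1$. Put $\|y\|_\rho^2=\frac12\Tr(\rho^2(y^*y+yy^*))$. There are a finite-dimensional $C^*$-algebra $N$ with a faithful tracial state, a unital completely positive map $\Psi:M_d\to N$, and a positive $\rho'\in N$ such that $\tau(\rho'^2)=1$, $e^{-1/\eta}\le\rho'\le e^{1/\eta}$, and
$$\big|\Tr(\rho y\rho y'^*)-\tau\big(\rho'\Psi(y)\rho'\Psi(y')^*\big)\big|\le\eta\|y\|_\rho\|y'\|_\rho\qquad(y,y'\in M_d).$$
\end{lem}

\begin{proof}
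Assume that $\rho$ is diagonal, with entries $\rho_i$. For $\theta$ uniform in $[0,1)$, partition the indices according to the value of $\lfloor\theta+\eta\log\rho_i\rfloor$. Let $N$ be the direct sum of the algebras $pM_dp$, over the projections $p$ that occur as blocks with positive probability $w_p$. Give $pM_dp$ its normalized trace, with weight $w_p\Tr(\rho^2p)$, and put
$$\Psi(y)=(pyp)_p,\qquad\rho'=\left(\Big(\frac{\Tr p}{\Tr(\rho^2p)}\Big)^{1/2}\rho p\right)_p.$$
Then $\tau$ is a state, $\tau(\rho'^2)=1$, and $\rho'$ satisfies the stated bounds. The difference to be estimated is
$$\sum_{i,j}\rho_i\rho_j\,\Pr[i\text{ and }j\text{ lie in different blocks}]\;y_{ij}\overline{y'_{ij}}.$$
The probability is at most $\eta|\log(\rho_i/\rho_j)|$, and $\rho_i\rho_j|\log(\rho_i/\rho_j)|\le\frac12(\rho_i^2+\rho_j^2)$. The Cauchy-Schwarz inequality finishes the proof.
\end{proof}

We can now prove the main theorem.

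\begin{mythe}
\label{main}
For all $n,m\ge2$ and all $X\in M_n\otimes M_m$,
$$\|X\|_{qc}\le\|X\|_{qa}\le\frac{\pi}{2}\|X\|_{qc}.$$
For every $C<\frac{\pi}{2}$, there are $n$ and $X\in M_n\otimes M_n$ with $\|X\|_{qa}>C\|X\|_{qc}$.
\end{mythe}

\begin{proof}
The inequalities are contained in Theorems \ref{HPfacts} and \ref{upper}. For the last assertion, suppose that $c>0$ and that $cY_k\in B_{qa}(n_k,n_k)$ for every $k$. It suffices to show that $c\le\frac2\pi$.

Fix $k$, and approximate $cY_k$ by an element $X$ of $B_q(n_k,n_k)$. Take a Schmidt decomposition of its vector, compress both unitaries to the supports, and conjugate the entries of the second one. This writes
$$X=\big(\Tr(\rho f_{ij}\rho f_{i'j'}'^*)\big),$$
where $f,f'\in M_{n_k}(M_d)$ are contractions and $\rho$ is as in Lemma \ref{bands}. Replacing $f$ by $\left(\begin{smallmatrix}0&f\\f^*&0\end{smallmatrix}\right)$, doing the same to $f'$, and replacing $\rho$ by $2^{-1/2}(\rho\oplus\rho)$ changes $X$ to $\frac12(X+X^*)$. As $Y_k=Y_k^*$, we may assume that $f$ and $f'$ are self-adjoint.

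The expression
$$\bE_x\sum_\ba\Tr\big(\rho\,\Phi^x_{R,j}f(\ba)\,\rho\,\Phi^x_{R',j}f'(\ba)^*\big)$$
is a fixed linear functional of $X$, and Lemma \ref{phi}(3) gives the value of this functional at $Y_k$. We choose $X$ so close to $cY_k$ that the expression is within $1/k$ of $c\,\delta_{j1}(1-2^{-R})(1-2^{-R'})$ for all $1\le R,R',j\le k$.

Fix $\eta>0$. For each $k$, let $N_k$, $\Psi_k$ and $\rho_k'$ be given by Lemma \ref{bands}, and let $\cT\subseteq\cM$ be the grading of Lemma \ref{algebra} for this sequence $(N_k)$. The $\rho_k'$ define a positive invertible element $\varrho\in\cT_0$ with $\tau(\varrho^2)=1$. From now on, $f$ and $f'$ denote their entrywise images under $\Psi_k$; these are still self-adjoint contractions. By Lemma \ref{phi}(2), we may define
$$F_{R,j}=g(\Phi_{R,j}f)\in\cT_j,\qquad F'_{R,j}=g(\Phi_{R,j}f')\in\cT_j.$$
By Lemma \ref{phi}(1) and (\ref{bessel}), these elements have $L^2$-norm at most $1$. The same two facts, applied before $\Psi_k$ with the norm $\|\cdot\|_\rho$, show that the errors from Lemma \ref{bands} total at most $\eta$ when summed over $\ba$ and $j$. Consequently, for all $R,R',j_0\ge1$,
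\begin{equation}
\label{value}
\Big|\sum_{\substack{j\le j_0\\ j\text{ odd}}}(-1)^{\lfloor j/2\rfloor}\tau\big(\varrho F_{R,j}\varrho F_{R',j}'^*\big)-c(1-2^{-R})(1-2^{-R'})\Big|\le\eta.
\end{equation}

We next show that the $F_{R,j}$ converge weakly to the components of a single contraction. For a finite sum $h$ of terms $g(t)$ with $t$ tame, define
$$\Lambda(h)=\Lim\tau\big(f^q\,(\lambda_R\otimes\id)(\pi_qh)\big).$$
For large $k$, the representation $\lambda_R$ preserves the traces of all words of a given bounded length. Since $f^q$ is a contraction and $\pi_q$ is a $*$-homomorphism, Lemma \ref{sampling} gives
$$|\Lambda(hh')|\le\|h\|_2\|h'\|_2.$$
Taking $h'=1$ shows that $\Lambda$ is well defined on $\cT$ and that $\Lambda(h)=\tau(Fh)$ for some $F\in L^2(\cM)$. The full inequality then gives $\|Fh\|_2\le\|h\|_2$ for all $h\in\cT$, so $F$ is a contraction in $\cM$. It is self-adjoint because every $f^q$ is.

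Let $h=g(t)$, with $t$ reduced and tame of order $j\ge1$. By Lemma \ref{sampling}, we may replace $\pi_qh$ by $P_j\pi_qh$ in the definition of $\Lambda(h)$. Hence
$$\tau(Fh)=\Lim\sum_\bb\tau\big(f_j^q(\bb)^*t^q(\bb)\big)=\Lim\bE_\bz\,\tau\big(K_{f_j^q}(\bz)^*K_{t^q}(\bz)\big).$$
By (\ref{bessel}) and the Cauchy-Schwarz inequality, the linearly dependent $\bz$ contribute at most $2^{(j-R)/2}\|K_t\|_\infty$. By (\ref{push}) and the definition of $\Phi_{R,j}$, the linearly independent $\bz$ contribute exactly $\tau(F_{R,j}^*h)$ in the limit over $k$. It follows that $F_{R,j}\to P_jF$ weakly in $L^2(\cM)$ as $R\to\cU$. In the same way, $F'_{R,j}\to P_jF'$ weakly for a self-adjoint contraction $F'\in\cM$.

For odd $j$, each $F_{R,j}$ is planar by Proposition \ref{planar}. The weak closure of a subspace equals its norm closure, so the odd part $F_o$ of $F$ lies in the $L^2$-closure of the planar elements. In (\ref{value}), let $R\to\cU$, then $R'\to\cU$, and then $j_0\to\infty$. We obtain
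$$\big|\tau\big(\varrho\,(\Theta F_o)\,\varrho\,F'\big)-c\big|\le\eta.$$
Theorem \ref{konig} now gives $c\le\frac2\pi+\eta$. Since $\eta>0$ was arbitrary, $c\le\frac2\pi$.
\end{proof}

A quantum XOR game of size $n$ is a self-adjoint $G\in M_n\otimes M_n$ of trace norm at most $1$ \cite{RV}. By \cite{Harris}, its entangled bias and its commuting bias are the numbers $\omega_t(G)=\sup\{|\Tr(GX)|:X\in B_t(n,n)\}$ for $t=qa$ and $t=qc$, respectively.

\begin{cor}
The supremum of $\omega_{qc}(G)/\omega_{qa}(G)$ over all non-zero quantum XOR games is $\frac{\pi}{2}$.
\end{cor}

\begin{proof}
By Theorem \ref{main} and duality, the supremum is $\frac\pi2$ if we allow arbitrary $G\in M_n\otimes M_n$. Given such a $G$, consider the self-adjoint element
$$\widehat G=E_{21}\otimes E_{21}\otimes G+E_{12}\otimes E_{12}\otimes G^*$$
of $M_{2n}\otimes M_{2n}$. Passing to corners gives $\omega_{qa}(\widehat G)\le2\omega_{qa}(G)$. The unitaries $\left(\begin{smallmatrix}0&U\\U^*&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&V\\V^*&0\end{smallmatrix}\right)$ give $\omega_{qc}(\widehat G)\ge2\omega_{qc}(G)$. A scalar multiple of $\widehat G$ is thus a game whose ratio is at least that of $G$.
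\end{proof}

In the last corollary, $\|\cdot\|_{jcb}$ and $\|\cdot\|_{cb}$ are the jointly completely bounded and completely bounded norms of a bilinear form, as in \cite{HM}, and $u^t(b,a)=u(a,b)$.

\begin{cor}
Every bilinear form $u$ on $M_n\times M_m$ can be written as $u=u_1+u_2$ with
$$\|u_1\|_{cb}+\|u_2^t\|_{cb}\le\frac{\pi}{2}\|u\|_{jcb}.$$
No smaller constant works for all $n$ and $m$.
\end{cor}

\begin{proof}
The norms $\|u\|_{cb}$ and $\|u^t\|_{cb}$ are dual to $\|X\|_h$ and $\|X^*\|_h$, respectively. Hence the minimum of the left side over all decompositions is the norm dual to $\max\{\|X\|_h,\|X^*\|_h\}$. By Theorems \ref{upper} and \ref{main}, it is enough to check that $\|\cdot\|_{jcb}$ is dual to $\|\cdot\|_{qa}$.

By definition, $\|u\|_{jcb}$ is the supremum of $|u(X)|$ over the matrices $X=(\la(U_{ij}\otimes V_{k\ell})\xi,\zeta\ra)$, where $U,V$ are contractions with finite-dimensional entries and $\xi,\zeta$ are unit vectors. These include $B_q(n,m)$. Conversely, by embezzlement \cite{vDH}, there are a finite-dimensional bipartite unit vector $\mu$ and isometries $W_i,W_i'$ such that $(W_1\otimes W_2)\mu$ and $(W_1'\otimes W_2')\mu$ are as close as we wish to $\xi\otimes\mu$ and $\zeta\otimes\mu$. The correlation in $\mu$ of the contractions $(W_1'^*(U_{ij}\otimes1)W_1)$ and $(W_2'^*(V_{k\ell}\otimes1)W_2)$ then approximates $X$. Thus every such $X$ belongs to $B_{qa}(n,m)$.
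\end{proof}

\end{document}
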